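\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\K}{\operatorname{K}}
\newcommand{\G}{\operatorname{G}}
\newcommand{\SK}{\operatorname{SK}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\lc}{\operatorname{lc}}
\newcommand{\cpt}{\operatorname{cpt}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\germ}{\operatorname{germ}}
\newcommand{\Proj}{\operatorname{Proj}}
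\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Br}{\operatorname{Br}}

\begin{document}

\title{Locally compact K-theory and uniqueness in the\\ equivariant Iwasawa main conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute $\K_1$ of the total ring of fractions of the Iwasawa algebra of $H\rtimes\Z_p$, for every finite group $H$ and every prime $p$, and find that the reduced norm is injective on it. This proves the uniqueness assertion in the main conjecture of Ritter and Weiss. The tool is the K-theory of locally compact modules, used as in Clausen's construction of Artin maps.
\end{abstract}

\section*{Introduction}

For a finite group $G$, the reduced norm identifies $\K_1(\Q_p[G])$ with the units in the center of $\Q_p[G]$. An element of this K-group is therefore determined by its values on characters. Iwasawa theory calls for a similar statement when
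$$G=H\rtimes\Gamma,$$
with $H$ finite and $\Gamma\simeq\Z_p$. Let $\mathcal{O}$ be the ring of integers in a finite extension of $\Q_p$, let $\Lambda(G)=\mathcal{O}[[G]]$, and let $\cQ(G)$ be its total ring of fractions. This is a semisimple algebra, so there is a reduced norm
$$\Nrd:\K_1(\cQ(G))\rightarrow Z(\cQ(G))^\times,$$
whose kernel is denoted $\SK_1(\cQ(G))$.

Suppose that $p$ is odd, that $\mathcal{O}=\Z_p$, and that $G$ is the Galois group over a number field $k$ of a totally real finite extension of its cyclotomic $\Z_p$-extension. The $p$-adic Artin $L$-functions then assemble to an element $L\in Z(\cQ(G))^\times$, and the Iwasawa module is refined by a class $\mho$ in the relative group $\K_0(\Lambda(G),\cQ(G))$. (Both depend on a finite set of places, which we suppress.) The \emph{equivariant main conjecture} of Ritter and Weiss \cite{RW1} says that there is a unique $\Theta\in\K_1(\cQ(G))$ with $\Nrd\Theta=L$, and that its boundary is $\mho$.

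When Iwasawa's $\mu$-invariant vanishes, Ritter--Weiss \cite{RW2} and Kakde \cite{Kak} proved this up to the uniqueness assertion. Uniqueness amounts to the vanishing of $\SK_1(\cQ(G))$, a question which goes back to \cite{RW1}. Our aim is to settle it. The method also finds the image of the reduced norm.

\begin{theorem}\label{main}
Let $p$ be any prime and $G=H\rtimes\Gamma$ as above. Put $A=\Lambda(G)[1/p]$, and let $Z$ be its center.
\begin{enumerate}
\item The reduced norm $\K_1(A)\rightarrow Z^\times$ is an isomorphism.
\item We have $\SK_1(\cQ(G))=0$.
\item An element $z\in Z(\cQ(G))^\times$ is a reduced norm if and only if, for every maximal ideal $\p$ of $Z$, the valuation $v_\p(z)$ is divisible by the Schur index $s_\p$ of the simple algebra $A/\p A$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{eimc}
In the arithmetic situation above there is exactly one $\Theta\in\K_1(\cQ(G))$ with $\Nrd\Theta=L$. If the $\mu$-invariant vanishes, or if $G$ has an abelian Sylow $p$-subgroup, then the equivariant main conjecture holds in full.
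\end{corollary}

\begin{remark}
As far as I know, the previously established cases of part 2 are those where the simple factors of $\cQ(G)$ have squarefree index, so that Wang's theorem \cite{Wa} applies. These include the cases where $p$ does not divide the order of the commutator subgroup of $G$, and where $G$ is a pro-$p$-group with an abelian subgroup of index $p$; see \cite{JN1} for a discussion. Lau \cite{La2} reduced the problem for odd $p$ to pro-$p$-groups with unramified coefficients, and the simple factors were described by Lau \cite{La1} and Forr\'as \cite{Fo}. Their indices are unbounded. If $p$ is odd and a generator of $\Gamma$ acts on $H=\Z/p^{n+1}$ by $1+p$, then one factor is a skew field of index $p^n$.
\end{remark}

\begin{remark}
The centers of these skew fields have cohomological dimension three, so part 2 is a case of Suslin's conjecture \cite{Su} that $\SK_1$ vanishes over such fields. The results on that conjecture for arithmetic surfaces, such as Bhaskhar's \cite{Bh}, keep the index prime to the residue characteristic. The difficult case here is that of $p$-power index.
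\end{remark}

Complete $\cQ(G)$ at $p$. The resulting algebra $\widehat{\cQ}$ lives over two-dimensional local fields, where Kato's class field theory controls the reduced norm. What we need is a way to come back from $\widehat{\cQ}$, and this is supplied by the following.

\begin{theorem}\label{retract}
The map $\K_1(A)\rightarrow\K_1(\widehat{\cQ})$ has a retraction, compatible with extension of the coefficient field.
\end{theorem}

\begin{remark}
For $G=\Gamma$ such a retraction comes from Birkhoff factorization: write a Laurent series as a product of a part which is invertible on the open unit disc and a part which lives outside it, and keep the first. For a noncommutative algebra it is unclear that such a recipe gives a homomorphism.

Instead we borrow the mechanism of Clausen's paper \cite{Cl}. There an idele is viewed as an automorphism of a locally compact module, hence as a loop in the K-theory of such modules. This loop is paired against the K-theory of the ring acting, and the result is analyzed using the fact that discrete modules and compact modules are both killed by Eilenberg swindles. We do the same. For a finite quotient $C$ of an order in $A$, a completed Laurent series ring tensored with $C$ is a locally compact $C$-module. The role of the idele is played by
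$$\omega=1-\gamma\otimes\gamma^{-1},$$
where $\gamma$ generates $\Gamma$. Pairing with $\omega$ gives a map to $\K_1(C)$. On power series this map is just reduction to $C$, because the power series form a compact submodule on which $\omega$ has cokernel $C$.
\end{remark}

\begin{remark}\label{witte}
The operator $\omega$ is familiar in noncommutative Iwasawa theory. Burns \cite{Bu}, Schneider--Venjakob \cite{SV} and Witte \cite{Wi} used it to split the localization sequence for the canonical Ore set, and modulo a power of $p$ our Proposition \ref{rho} is a splitting of the kind found in \cite{Wi}. The further steps taken here are to pass to the $p$-adic completion and then to invert $p$. For the latter we have to give up the group ring and work with a hereditary order.
\end{remark}

\tableofcontents

\section{Locally compact modules}\label{lcsec}

In this section we set up the small part of locally compact K-theory that we need. None of it is new. Modules are right modules unless we say otherwise, and $\K$ is nonconnective K-theory. Additive categories carry the split exact structure. Fix a finite ring $C$.

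\begin{definition}
Let $\lc(C)$ be the additive category of topological $C$-modules which are direct summands of
$$C((x))\simeq\prod_{\mathbb{N}}C\oplus\bigoplus_{\mathbb{N}}C,$$
with continuous linear maps. Let $\cpt(C)$, $\disc(C)$ and $\Proj(C)$ be the full subcategories on the summands of $\prod_{\mathbb{N}}C$, of $\bigoplus_{\mathbb{N}}C$, and of the $C^n$ respectively. Let $\germ(C)$ be the quotient of $\lc(C)$ by the maps which vanish on some open submodule.
\end{definition}

Up to idempotent completion, $\germ(C)$ is both the quotient of $\lc(C)$ by $\disc(C)$ and the quotient of $\cpt(C)$ by $\Proj(C)$. By Schlichting's localization theorem \cite{Sch}, both presentations give Verdier sequences on bounded derived categories, again up to idempotent completion. Now $\K(\disc(C))$ vanishes by a swindle with sums, and $\K(\cpt(C))$ vanishes by a swindle with products. Hence
\begin{equation}\label{swindle}
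\K(\lc(C))\overset{\sim}{\longrightarrow}\K(\germ(C))\overset{\sim}{\longrightarrow}\Sigma\K(C).
\end{equation}
This is Sho Saito's delooping theorem \cite{Sa}. In the language of \cite{Cl} Section 3.1, it is the calculation of the K-theory of the cone of $\Perf(C)\rightarrow 0$.

\begin{definition}
Let $S$ be a ring. A \emph{locally compact $(S,C)$-bimodule} is an object $N$ of $\lc(C)$ with a left action of $S$. It defines a functor $-\otimes_SN:\Proj(S)\rightarrow\lc(C)$. An automorphism $\omega$ of the bimodule $N$ gives a class in $\K_1$ of the category of exact functors from $\Perf(S)$ to $\operatorname{D}^b(\lc(C))$. Pairing with this class and applying (\ref{swindle}), we obtain
$$\ind(N,\omega):\K_i(S)\rightarrow\K_{i+1}(\lc(C))\simeq\K_i(C).$$
\end{definition}

\begin{proposition}\label{index}
Let $N$ and $\omega$ be as above.
\begin{enumerate}
\item If $V$ is an $(S',S)$-bimodule which is finitely generated projective over $S$, then
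$$\ind(N,\omega)\circ(-\otimes_{S'}V)=\ind(V\otimes_SN,1\otimes\omega).$$
\item If $C'$ is a finite ring and $W$ is a finite $(C,C')$-bimodule which is projective over $C'$, then
$$(-\otimes_CW)\circ\ind(N,\omega)=\ind(N\otimes_CW,\omega\otimes1).$$
\item Let $S_0\rightarrow S$ be a ring map, and let $M\subset N$ be an open submodule which lies in $\cpt(C)$ and is stable under $S_0$ and $\omega$. Suppose that $M/\omega M$ lies in $\Proj(C)$. Then the composite
$$\K_i(S_0)\rightarrow\K_i(S)\overset{\ind(N,\omega)}{\longrightarrow}\K_i(C)$$
is induced by $-\otimes_{S_0}(M/\omega M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Claim 1 holds by definition. For claim 2, since $W$ is finite, $-\otimes_CW$ commutes with both sums and products. It thus preserves all the categories above and is compatible with (\ref{swindle}).

For claim 3, recall how the boundary map of a Verdier sequence $\mathcal{A}\rightarrow\mathcal{B}\rightarrow\mathcal{B}/\mathcal{A}$ acts on $\K_1$. If an endomorphism in $\mathcal{B}$ has cofiber in $\mathcal{A}$, then its class in $\K_1(\mathcal{B}/\mathcal{A})$ is sent to the class of the cofiber. (This fixes our signs.) Take for $\mathcal{A}$ and $\mathcal{B}$ the categories of exact functors from $\Perf(S_0)$ to $\Perf(C)$ and to $\operatorname{D}^b(\cpt(C))$. The functor $-\otimes_{S_0}M$ has the endomorphism $\omega$, with cofiber $-\otimes_{S_0}(M/\omega M)$. The inclusion $M\rightarrow N$ is an isomorphism in $\germ(C)$ commuting with $S_0$ and $\omega$. Finally, evaluation of functors maps the Verdier sequence for $\mathcal{A}\subset\mathcal{B}$, tensored with $\Perf(S_0)$, to the one for $\Proj(C)\subset\cpt(C)$. So pairing with $\K_i(S_0)$ commutes with the boundary maps, and the claim follows.
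\end{proof}

\section{The retraction}\label{retsec}

Here we prove Theorem \ref{retract}. It is convenient to forget about groups. Let $E$ be a finite-dimensional semisimple $\Q_p$-algebra, and let $\sigma$ be an automorphism of $E$ with $\sigma^q=1$, where $q$ is a power of $p$.

\subsection{Definitions and first properties}

Put $R=\Z_p[[T]]$, and let $\widehat{R}$ be the $p$-adic completion of $R[1/T]$. This is a complete discrete valuation ring with residue field $\F_p((T))$.

\begin{definition}
For a $\sigma$-stable order $\h\subset E$, let $\h[\gamma^{\pm1}]$ be the skew Laurent ring with $\gamma h\gamma^{-1}=\sigma(h)$. The element $T=\gamma^q-1$ is central in it. Define
$$\Lambda=\h[\gamma^{\pm1}]\otimes_{\Z_p[\gamma^{\pm q}]}R,\qquad B=\Lambda\otimes_R\widehat{R},$$
$$A=\Lambda[1/p],\qquad\cQ=\Lambda\otimes_R\operatorname{Frac}(R),\qquad\widehat{\cQ}=B[1/p].$$
\end{definition}

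The last three rings do not depend on $\h$. For $E=\mathcal{O}[H][1/p]$, with $\sigma$ conjugation by a generator of $\Gamma$, they are the rings of the introduction. We will prove Theorems \ref{main} and \ref{retract} for all $(E,\sigma)$.

Every $\sigma$-stable order is contained in a $\sigma$-stable hereditary order. Indeed, replacing an order by the left order of its radical commutes with $\sigma$, and it strictly enlarges the order unless the order is hereditary (\cite{Re} Section 39). From now on $\h$ is hereditary, and $J$ denotes its radical. Thus $J$ is a $\sigma$-stable invertible ideal, it contains $p$, and it is nilpotent modulo $p$. We write $\Lambda/J$ and $B/J$ for the quotients by the invertible ideals $J\Lambda$ and $JB$.

\begin{lemma}\label{resolution}
If $M$ is a $\Lambda$-module which is finitely generated over $\Z_p$, there is an exact sequence
$$0\rightarrow M\otimes_\h\Lambda\rightarrow M\otimes_\h\Lambda\rightarrow M\rightarrow0,$$
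whose first map is $m\otimes s\mapsto m\otimes s-m\gamma\otimes\gamma^{-1}s$.
\end{lemma}

\begin{proof}
With $\h[\gamma^{\pm1}]$ in place of $\Lambda$, this is the usual resolution of a module over a skew Laurent ring. Tensor it over $\Z_p[\gamma^{\pm q}]$ with the completion $R$. This is exact, and it does not change $M$, which is already $(p,T)$-adically complete.
\end{proof}

\begin{lemma}\label{regular}
\begin{enumerate}
\item The ring $\Lambda$ has finite global dimension.
\item The ring $B/J$ is semisimple, and $B$ is hereditary.
\item The map $\G_0(\Lambda/J)\rightarrow\G_0(B/J)$ on Grothendieck groups of finitely generated modules is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Lambda$ is finite over the local ring $R$, for claim 1 it is enough to bound the projective dimension of a simple module $M$. Such an $M$ is finite. As $\h$ is hereditary and $\Lambda$ is flat over $\h$, the module $M\otimes_\h\Lambda$ has projective dimension at most $1$. By Lemma \ref{resolution}, $M$ has projective dimension at most $2$.

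For claim 2, the ring $(\h/J)[\gamma^{\pm1}]$ has no nonzero nilpotent ideal, as one sees by looking at leading coefficients. Hence its localization over $\F_p(T)$ is semisimple. The ring $B/J$ is obtained from this by the separable extension $\F_p((T))/\F_p(T)$, so it is semisimple too. Then $JB$ is the radical of the $\widehat{R}$-order $B$, and it is invertible, so $B$ is hereditary.

For claim 3, we have $B/J=(\Lambda/J)[1/T]$. So the map is onto, and its kernel is generated by the classes of finite $\Lambda/J$-modules $M$. These classes vanish by Lemma \ref{resolution}, since $M\otimes_\h\Lambda$ is again killed by $J$.
\end{proof}

Let $K'$ be a finite extension of $\Q_p$. We use primes to denote the objects attached to $E'=E\otimes_{\Q_p}K'$, its automorphism $\sigma\otimes1$, and a $\sigma$-stable hereditary order $\h'$ containing $\h$.

\subsection{The retraction for orders}

\begin{proposition}\label{rho}
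For $i=0,1$ there is a retraction $\rho:\K_i(B)\rightarrow\K_i(\Lambda)$ of the natural map. It commutes with the automorphism $j$ of both groups given by tensoring with the invertible ideal generated by $J$. It also commutes with base change from $\h$ to $\h'$.
\end{proposition}

\begin{proof}
Consider the finite rings
$$C=\Lambda/(p^m,\gamma^r-1)=\h[\gamma^{\pm1}]/(p^m,\gamma^r-1),$$
where $m\geq1$ and $r$ is a power of $p$ divisible by $q$. We have $\K_i(\Lambda)=\varprojlim_C\K_i(C)$ for $i=0,1$: for $i=0$ by lifting idempotents, and for $i=1$ by \cite{FK} Proposition 1.5.1. So it suffices to give compatible maps to the $\K_i(C)$.

Put
$$N=B\otimes_\h C,\qquad M=\Lambda\otimes_\h C.$$
As right $C$-modules these are $\bigoplus_{0\leq a<q}\gamma^aC((T))$ and $\bigoplus_{0\leq a<q}\gamma^aC[[T]]$. Thus $N$ is a locally compact $(B,C)$-bimodule for the $T$-adic topology, and $M$ is an open submodule in $\cpt(C)$ which is stable under $\Lambda$. Define
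$$\delta(b\otimes c)=b\gamma\otimes\gamma^{-1}c,\qquad\omega=1-\delta.$$
Since $\gamma$ normalizes $\h$, these are well-defined continuous endomorphisms of the bimodule $N$, and they preserve $M$. Moreover
$$\omega\cdot(1+\delta+\cdots+\delta^{r-1})=1-\delta^r$$
is left multiplication by $1-\gamma^r$, which is a unit of $\widehat{R}$. Hence $\omega$ is an automorphism of $N$. We set
$$\rho_C=\ind(N,\omega):\K_i(B)\rightarrow\K_i(C).$$
By Proposition \ref{index} part 2, these maps are compatible as $C$ varies, so they define $\rho$. On the other hand,
$$M/\omega M=\Lambda\otimes_{\h[\gamma^{\pm1}]}C=C$$
as a $(\Lambda,C)$-bimodule. By Proposition \ref{index} part 3, the restriction of $\rho_C$ to $\K_i(\Lambda)$ is reduction to $C$. Thus $\rho$ is a retraction.

We treat the two compatibilities together. Let $W=\h'$, or else let $W=J$ and $\h'=\h$. In both cases $W$ is a $\sigma$-stable $(\h,\h')$-bimodule which is projective over $\h'$. For $S=\Lambda$, $B$ or $C$, the rule $\gamma w=\sigma(w)\gamma$ identifies $S\otimes_\h W$ with $W\otimes_{\h'}S'$. Call this $(S,S')$-bimodule $W_S$. The maps under discussion are given by $-\otimes_SW_S$. Now
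$$N\otimes_CW_C=B\otimes_\h W\otimes_{\h'}C'=W_B\otimes_{B'}N',$$
and both $\delta\otimes1$ and $1\otimes\delta'$ act on the middle term by
$$b\otimes w\otimes c\mapsto b\gamma\otimes\sigma^{-1}(w)\otimes\gamma^{-1}c.$$
Parts 1 and 2 of Proposition \ref{index} finish the proof.
\end{proof}

\subsection{Inverting $p$}

By Lemma \ref{regular}, the K-theory of $\Lambda$ and of $B$ agrees with their G-theory. Quillen's localization and d\'evissage theorems \cite{Q}, together with the flatness of $\Lambda\rightarrow B$, give a commutative diagram with exact rows
$$\xymatrix{
\G_1(\Lambda/J)\ar[r]\ar[d] & \K_1(\Lambda)\ar[r]\ar[d] & \K_1(A)\ar[r]\ar[d] & \G_0(\Lambda/J)\ar[r]\ar[d]^{\simeq} & \K_0(\Lambda)\ar[d] \\
\G_1(B/J)\ar[r] & \K_1(B)\ar[r] & \K_1(\widehat{\cQ})\ar[r] & \G_0(B/J)\ar[r] & \K_0(B).}$$
In this subsection we write $\K_1$ additively.

\begin{lemma}\label{chase}
\begin{enumerate}
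\item The group $\K_1(\widehat{\cQ})$ is the sum of the images of $\K_1(A)$ and $\K_1(B)$.
\item If $y\in\K_1(A)$ maps into the image of $\K_1(B)$, then $y$ comes from $\K_1(\Lambda)$.
\item The kernel of $\K_1(B)\rightarrow\K_1(\widehat{\cQ})$ is $(1-j)\K_1(B)$.
\item The subgroup $(1-j)\K_1(\Lambda)$ maps to zero in $\K_1(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fourth vertical map is bijective by Lemma \ref{regular}, and the fifth is injective by Proposition \ref{rho}. Claims 1 and 2 follow by a diagram chase.

For claim 3, since $B/J$ is semisimple, $\G_1(B/J)=\K_1(B/J)$ consists of classes of invertible matrices. Each of these lifts to some $u\in\operatorname{GL}_n(B)$, because $JB$ is the radical. The matrix $u$ acts on the exact sequence
$$0\rightarrow B^n\otimes_BJB\rightarrow B^n\rightarrow(B/J)^n\rightarrow0.$$
So the image in $\K_1(B)$ of the class of $u$ modulo $J$ is $[u]-j[u]$.

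Claim 4 holds because $J\Lambda$ becomes the unit ideal when $p$ is inverted.
\end{proof}

\begin{proof}[Proof of Theorem \ref{retract}]
Write an element of $\K_1(\widehat{\cQ})$ as the image of $y+u$, with $y\in\K_1(A)$ and $u\in\K_1(B)$. Define its retraction to be
$$\varrho(y+u)=y+\rho(u)\in\K_1(A).$$
We must check that this is zero if $y+u$ is zero in $\K_1(\widehat{\cQ})$. In that case, by Lemma \ref{chase}, $y$ lifts to some $\widetilde{y}\in\K_1(\Lambda)$, and $\widetilde{y}+u=(1-j)v$ in $\K_1(B)$ for some $v$. Applying $\rho$ and using Proposition \ref{rho}, we find
$$\widetilde{y}+\rho(u)=(1-j)\rho(v)$$
in $\K_1(\Lambda)$. This vanishes in $\K_1(A)$ by Lemma \ref{chase} part 4.

Thus $\varrho$ is a well-defined homomorphism, and it is visibly a retraction. It commutes with base change from $E$ to $E'$ because $\rho$ does.
\end{proof}

\section{Two-dimensional local fields}\label{localsec}

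In this section a \emph{two-dimensional local field} is a complete discretely valued field of characteristic zero whose residue field is a non-archimedean local field. A finite extension of such a field is another one. We use the following results of Kato.

\begin{theorem}[\cite{Ka1}, \cite{Ka2}]\label{kato}
Let $F$ be a two-dimensional local field.
\begin{enumerate}
\item There is an isomorphism $\inv_F:H^3(F,\Q/\Z(2))\simeq\Q/\Z$, compatible with corestriction.
\item For $\alpha\in\Br(F)$, let $\Phi_\alpha:F^\times\rightarrow\Q/\Z$ be the character $a\mapsto\inv_F(a\cup\alpha)$. Then $\alpha\mapsto\Phi_\alpha$ is injective, and the kernel of $\Phi_\alpha$ is the group of reduced norms from any central simple algebra in the class $\alpha$.
\item (\cite{Ka1} Section 4, Lemma 5.) If the residue field has characteristic $p$, then a class of order $p$ in $\Br(F)$ which is not split by any unramified extension has index $p$.
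\end{enumerate}
\end{theorem}

Part 3 only uses that the residue field has degree $p$ over its subfield of $p$-th powers. The goal of this section is the following consequence, for which I claim no originality. Its proof is Wang's induction.

\begin{proposition}\label{localsk}
For a central simple algebra $D$ over a two-dimensional local field $F$, we have $\SK_1(D)=0$.
\end{proposition}

\begin{lemma}\label{perind}
Over a two-dimensional local field, the index of a Brauer class is equal to its order.
\end{lemma}

\begin{proof}
By induction on the order, it suffices to split a class $\alpha$ of prime order $\ell$ by an extension of degree $\ell$. If $\alpha$ is not split by an unramified extension, then $\ell$ is the residue characteristic and Theorem \ref{kato} part 3 applies.

Otherwise, by Witt's theorem, $\alpha=\alpha_0+(\chi,\pi)$. Here $\pi$ is a uniformizer, $\chi$ is an unramified character, $\alpha_0$ comes from the residue field, and $\ell$ kills $\chi$ and $\alpha_0$. Take an unramified extension of degree $\ell$ which kills $\chi$. It also kills $\alpha_0$, since the residue field is a local field.
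\end{proof}

\begin{proof}[Proof of Proposition \ref{localsk}]
By Morita invariance and primary decomposition, we can assume that $D$ is a division algebra of index $\ell^n$ for a prime $\ell$. We argue by induction on $n$, for all $F$ at once, the case $n=0$ being trivial.

Let $x\in D^\times$ have reduced norm $1$, and choose a maximal subfield containing $x$. An extension of $F$ of degree prime to $\ell$ is injective on $\SK_1(D)$. After making such an extension, we can assume that the Galois closure of our subfield has $\ell$-power degree. The subfield then contains a cyclic extension $F_1/F$ of degree $\ell$, with generating automorphism $s$. So $x$ lies in the centralizer $D_1$ of $F_1$, which is a division algebra of index $\ell^{n-1}$ over $F_1$.

We claim that
\begin{equation}\label{norms}
F_1^\times=F^\times\cdot\Nrd(D_1^\times).
\end{equation}
Let $\alpha$ and $\alpha_1$ be the classes of $D$ and $D_1$. By Theorem \ref{kato} and Lemma \ref{perind}, the images of $\Phi_\alpha$ and $\Phi_{\alpha_1}$ are cyclic of orders $\ell^n$ and $\ell^{n-1}$. For $a\in F^\times$, the projection formula gives $\Phi_{\alpha_1}(a)=\ell\,\Phi_\alpha(a)$. So $F^\times$ already maps onto the image of $\Phi_{\alpha_1}$, and this is (\ref{norms}).

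Now $\Nrd_{D_1}(x)$ has norm $1$ in $F$. By Hilbert's Theorem 90 it equals $s(w)/w$ for some $w\in F_1^\times$. By (\ref{norms}), we can take $w=\Nrd_{D_1}(y)$ with $y\in D_1^\times$. Choose $g\in D^\times$ inducing $s$ on $F_1$ by conjugation. Then $g$ normalizes $D_1$, and the commutator $gyg^{-1}y^{-1}\in D_1^\times$ has the same reduced norm over $F_1$ as $x$. By induction, it differs from $x$ by a product of commutators in $D_1^\times$. Hence $x$ is trivial in $\K_1(D)$.
\end{proof}

\section{The reduced norm}

We return to the notation of Section \ref{retsec}, and we write $\K_1$ multiplicatively again. First we record the structure of the center $Z$ of $A$. For group algebras this is well known; see \cite{RW1}.

\begin{lemma}\label{center}
\begin{enumerate}
\item For a sufficiently large finite Galois extension $K'/\Q_p$, with ring of integers $\mathcal{O}'$, the ring $A'=A\otimes_{\Q_p}K'$ is a product of matrix algebras over rings of the form $\mathcal{O}'[[x-1]][1/p]$, where $1+T$ is a $p$-power of $x$.
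\item The ring $Z$ is a product of Dedekind domains, finite over $R[1/p]$, and $A$ is an Azumaya algebra over $Z$.
\item If $F$ is the fraction field of a factor of $Z$, then $\widehat{F}=F\otimes_R\widehat{R}$ is a field. It is a two-dimensional local field.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $K'$ so that $E'$ is a product of matrix algebras over $K'$. Consider a $\sigma$-orbit of simple factors $\operatorname{M}_n(K')$, say of length $w$. It contributes to $E'[\gamma^{\pm1}]$ the ring of $w\times w$ matrices over $\operatorname{M}_n(K')[\gamma^{\pm w}]$. The automorphism $\sigma^w$ of $\operatorname{M}_n(K')$ is conjugation by some $c$, and $c^{q/w}$ is a scalar. After enlarging $K'$ and rescaling $c$, we can assume $c^{q/w}=1$.

Then $x=c^{-1}\gamma^w$ is central in $\operatorname{M}_n(K')[\gamma^{\pm w}]$, this ring is $\operatorname{M}_n(K'[x^{\pm1}])$, and $x^{q/w}=1+T$. Since
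$$\mathcal{O}'[[T]][x]/(x^{q/w}-1-T)=\mathcal{O}'[[x-1]],$$
we get claim 1. Claim 2 follows by Galois descent.

For claim 3, each field $\operatorname{Frac}(\mathcal{O}'[[x-1]])$ has just one valuation over the prime $(p)$ of $R$. The factors of $F\otimes_{\Q_p}K'$ are fields of this form, and the Galois group permutes them transitively. So $F$ also has just one such valuation, and $\widehat{F}$ is the completion there. Its residue field is finite over $\F_p((T))$.
\end{proof}

Thus $\widehat{\cQ}$ is a product of central simple algebras over the fields $\widehat{F}$. By Proposition \ref{localsk}, the reduced norm is injective on $\K_1(\widehat{\cQ})$, and likewise on $\K_1(\widehat{\cQ}')$. The next lemma is needed only for the statements about the image.

\begin{lemma}\label{reciprocity}
Every $z\in Z^\times$ is a reduced norm from $\widehat{\cQ}$.
\end{lemma}

\begin{proof}
We work in a single factor, with fraction field $F$. Let $\alpha\in\Br(F)$ be the class of the corresponding factor of $\cQ$. The completions of $F$ at the height one primes of the integral closure of $R$ are two-dimensional local fields. The reciprocity law for two-dimensional complete normal local rings (\cite{Ka3} Section 5, \cite{Sai}) says that the local invariants of any class in $H^3(F,\Q/\Z(2))$ at these primes add up to zero.

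Apply this to $z\cup\alpha$. At a maximal ideal $\p$ of $Z$, the element $z$ is a unit and $A$ is Azumaya. So the class comes from the cohomology of the completed local ring. This vanishes in degree three, because the residue field is a $p$-adic field. By Lemma \ref{center} only one prime remains, so the invariant at $\widehat{F}$ vanishes as well. Now use Theorem \ref{kato} part 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{retract}, $\K_1(A)$ injects into $\K_1(\widehat{\cQ})$. Therefore the reduced norm is injective on $\K_1(A)$.

For surjectivity, let $z\in Z^\times$. By Lemma \ref{reciprocity}, $z=\Nrd u$ for some $u\in\K_1(\widehat{\cQ})$. We claim that $z=\Nrd\varrho(u)$. This can be checked after extending coefficients to a field $K'$ as in Lemma \ref{center}. As $A'$ is a product of matrix algebras over commutative rings, there is a $y\in\K_1(A')$ with $\Nrd y=z$. The images of $y$ and $u$ in $\K_1(\widehat{\cQ}')$ have the same reduced norm, so they agree. Applying the retraction for $E'$, we see that $y$ is the image of $\varrho(u)$. This gives the claim, and with it part 1.

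For parts 2 and 3, the ring $A$ is hereditary, and its simple modules correspond to the maximal ideals $\p$ of $Z$. So we have a localization sequence
$$\K_1(A)\rightarrow\K_1(\cQ)\overset{\partial}{\longrightarrow}\bigoplus_\p\Z\rightarrow\K_0(A).$$
We compute $\partial$. Suppose that $A$ has degree $n$ at $\p$. The simple module there has dimension $ns_\p$ over $Z/\p$. For $x\in A\cap\cQ^\times$, the $Z$-module $A/xA$ has length $n\,v_\p(\Nrd x)$ at $\p$. Such elements $x$ generate $\K_1(\cQ)$, so
\begin{equation}\label{boundary}
v_\p(\Nrd x)=s_\p\cdot\partial_\p(x)\qquad\text{for all }x\in\K_1(\cQ).
\end{equation}

If $\Nrd x=1$, then (\ref{boundary}) shows that $x$ comes from some $y\in\K_1(A)$. This $y$ has reduced norm $1$, so it is trivial by part 1. That proves part 2.

Formula (\ref{boundary}) also shows that the condition in part 3 is necessary. To see that it is sufficient, note first that $\partial$ is onto. Indeed, a simple $A$-module is of the form $M[1/p]$ with $M$ as in Lemma \ref{resolution}, and so its class in $\K_0(A)$ is zero. Given $z$ satisfying the condition, we can therefore choose $x$ with $\partial_\p(x)=v_\p(z)/s_\p$ for all $\p$. Then $z/\Nrd x$ lies in $Z^\times$, and part 1 applies.
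\end{proof}

\begin{proof}[Proof of Corollary \ref{eimc}]
Theorem \ref{main} part 2 shows that there is at most one $\Theta$ with $\Nrd\Theta=L$.

For existence we use the following consequence of Wiles's main conjecture, which needs no hypothesis on $\mu$ (\cite{RW1} Theorem 16; see also \cite{JN1}). There is an $x\in\K_1(\cQ(G))$ with boundary $\mho$, and $L/\Nrd x$ is a unit in the integral closure of $R$ in $Z(\cQ(G))$. In particular $L/\Nrd x$ lies in $Z^\times$. By Theorem \ref{main} part 1 it is a reduced norm, and hence so is $L$.

Finally, some element with reduced norm $L$ is known to have boundary $\mho$ if $\mu=0$ (\cite{RW2}, \cite{Kak}), or if $G$ has an abelian Sylow $p$-subgroup (\cite{JN2}). By uniqueness, that element is $\Theta$.
\end{proof}

\begin{remark}
Theorem \ref{main} part 1 is false before inverting $p$. The reduced norm on $\K_1(\Lambda(G))$ can have a kernel, since for $G=H\times\Gamma$ this kernel contains $\SK_1(\mathcal{O}[H])$. What we have shown is that the kernel is always exactly the subgroup which dies in $\K_1(\Lambda(G)[1/p])$.
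\end{remark}

\begin{remark}
We have not proved Suslin's conjecture for every division algebra over $\operatorname{Frac}(\Z_p[[T]])$. Section \ref{localsec} applies to the completion of any such algebra, but Section \ref{retsec} depends on the element $\gamma$, which lets the single operator $\omega$ cut out the diagonal. I do not know what should replace $\omega$ for a general order over $\Z_p[[T]]$.
\end{remark}

\begin{thebibliography}{RW2}

\bibitem[Bh]{Bh} N. Bhaskhar, \emph{Reduced Whitehead groups of prime exponent algebras over $p$-adic curves}, Doc. Math. 26 (2021).

\bibitem[Bu]{Bu} D. Burns, \emph{On main conjectures in non-commutative Iwasawa theory and related conjectures}, J. reine angew. Math. 698 (2015).

\bibitem[Cl]{Cl} D. Clausen, \emph{A K-theoretic approach to Artin maps}, arXiv preprint (2017).

\bibitem[Fo]{Fo} B. Forr\'as, \emph{On the Wedderburn decomposition of the total ring of quotients of certain Iwasawa algebras}, arXiv preprint (2024).

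\bibitem[FK]{FK} T. Fukaya and K. Kato, \emph{A formulation of conjectures on $p$-adic zeta functions in noncommutative Iwasawa theory}, Amer. Math. Soc. Transl. Ser. 2, 219 (2006).

\bibitem[JN1]{JN1} H. Johnston and A. Nickel, \emph{Hybrid Iwasawa algebras and the equivariant Iwasawa main conjecture}, Amer. J. Math. 140 (2018).

\bibitem[JN2]{JN2} H. Johnston and A. Nickel, \emph{An unconditional proof of the abelian equivariant Iwasawa main conjecture and applications}, arXiv preprint (2020).

\bibitem[Kak]{Kak} M. Kakde, \emph{The main conjecture of Iwasawa theory for totally real fields}, Invent. Math. 193 (2013).

\bibitem[Ka1]{Ka1} K. Kato, \emph{A generalization of local class field theory by using K-groups I}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 26 (1979).

\bibitem[Ka2]{Ka2} K. Kato, \emph{A generalization of local class field theory by using K-groups II}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 27 (1980).

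\bibitem[Ka3]{Ka3} K. Kato, \emph{A Hasse principle for two dimensional global fields}, J. reine angew. Math. 366 (1986).

\bibitem[La1]{La1} I. Lau, \emph{On the Iwasawa algebra for pro-$l$ Galois groups}, Math. Z. 272 (2012).

\bibitem[La2]{La2} I. Lau, \emph{When do reduced Whitehead groups of Iwasawa algebras vanish? A reduction step}, J. Pure Appl. Algebra 216 (2012).

\bibitem[Q]{Q} D. Quillen, \emph{Higher algebraic K-theory I}, Lecture Notes in Math. 341 (1973).

\bibitem[Re]{Re} I. Reiner, \emph{Maximal orders}, Academic Press (1975).

\bibitem[RW1]{RW1} J. Ritter and A. Weiss, \emph{Toward equivariant Iwasawa theory II}, Indag. Math. 15 (2004).

\bibitem[RW2]{RW2} J. Ritter and A. Weiss, \emph{On the ``main conjecture'' of equivariant Iwasawa theory}, J. Amer. Math. Soc. 24 (2011).

\bibitem[Sa]{Sa} Sho Saito, \emph{On Previdi's delooping conjecture for K-theory}, Algebra Number Theory 9 (2015).

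\bibitem[Sai]{Sai} Shuji Saito, \emph{Class field theory for two dimensional local rings}, Adv. Stud. Pure Math. 12 (1987).

\bibitem[Sch]{Sch} M. Schlichting, \emph{Delooping the K-theory of exact categories}, Topology 43 (2004).

\bibitem[SV]{SV} P. Schneider and O. Venjakob, \emph{Localizations and completions of skew power series rings}, Amer. J. Math. 132 (2010).

\bibitem[Su]{Su} A. Suslin, \emph{$SK_1$ of division algebras and Galois cohomology}, Adv. Soviet Math. 4 (1991).

\bibitem[Wa]{Wa} S. Wang, \emph{On the commutator group of a simple algebra}, Amer. J. Math. 72 (1950).

\bibitem[Wi]{Wi} M. Witte, \emph{On a localisation sequence for the K-theory of skew power series rings}, J. K-Theory 11 (2013).

\end{thebibliography}

\end{document}
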